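\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}

\title[The optimal pinching constant for Einstein five-manifolds]{The optimal pinching constant for closed Einstein manifolds of dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
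Let $(M^5,g)$ be a closed Einstein manifold with $\Ric=4g$, and let $W$ be its Weyl curvature operator. We show that if $M$ does not have constant curvature, then
\[
\max_M|W|^2\geqslant18,
\]
with equality exactly when $M$ is covered by the Einstein product $\Sph^2\times\Sph^3$. This determines the second best Einstein metric in dimension five.
\end{abstract}

\maketitle
\tableofcontents

\section{Main theorem}

Let $(M^n,g)$ be a closed connected Einstein manifold with $\Ric=(n-1)g$. Its curvature operator on $2$-forms is $I+W$, where $W$ is the Weyl operator. We use the norm $|W|^2=\tr W^2=\frac14\sum W_{ijkl}^2$.

In 1985, Huisken \cite{Huisken} proved a pinching theorem which implies that $M$ has constant curvature if $|W|$ is everywhere below an explicit constant. For $n=5$ his condition reads $|W|^2<1$. In 1999, Gursky and LeBrun obtained the optimal result in dimension four.

\begin{theorem}[Gursky--LeBrun \cite{GL}]
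Let $M^4$ be a closed oriented Einstein manifold with $\Ric=3g$ and $W^+\not\equiv0$. Then
\[
\int_M\big(|W^+|^2-6\big)\geqslant0,
\]
and equality holds if and only if $\nabla W^+\equiv0$.
\end{theorem}

Thus, among Einstein four-manifolds of nonconstant curvature, the Fubini--Study metric on $\CC P^2$ minimizes $\max_M|W|$. Equivalently, it minimizes the largest angle between the curvature operator and the identity. A metric with this property is called a \emph{second best Einstein metric}. The problem of finding it in higher dimensions goes back to B\"ohm and Wilking; see Poljsak \cite{Poljsak}. The expected answer is the following.

\begin{conjecture}\label{conj}
For $n\geqslant5$, the Einstein product $\Sph^{\lfloor n/2\rfloor}\times\Sph^{\lceil n/2\rceil}$ is a second best Einstein metric.
\end{conjecture}

Gap theorems for the Weyl tensor in higher dimensions were proved by Singer \cite{Singer}, Tran \cite{Tran} and Branca--Catino--Dameno--Mastrolia \cite{BCDM}, among others. They combine the Bochner formula for $W$ with a bound of its cubic term by a multiple of $|W|^3$. In low dimensions this method cannot prove Conjecture~\ref{conj}, because the cubic term is larger on the Weyl operator of $\CC P^2$, extended by zero, than on that of the product of spheres. For $n=5$, the best possible bound gives only $\max_M|W|^2\geqslant32/3$ (see Remark~\ref{rem:cubic}), while the conjectured value is $18$. Assuming an algebraic conjecture of B\"ohm and Wilking, Poljsak \cite{Poljsak} obtained partial results in some dimensions below twelve.

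We prove Conjecture~\ref{conj} for $n=5$, together with uniqueness. Dimensions $n\geqslant6$ are not treated here. Write $\Sph^k(r)$ for the round sphere of radius $r$.

\begin{theorem}\label{thm:main}
Let $(M^5,g)$ be a closed connected Einstein manifold with $\Ric=4g$. If $M$ does not have constant curvature, then
\[
\max_M|W|^2\geqslant18 .
\]
Equality holds if and only if the universal cover of $M$ is isometric to $\Sph^2(1/2)\times\Sph^3(1/\sqrt2)$.
\end{theorem}

In scale-invariant form, a closed Einstein five-manifold with scalar curvature $R>0$ and $\sum R_{ijkl}^2\leqslant\frac7{25}R^2$ is covered by a round sphere or by a product of two round spheres. There is no further gap above $18$; see Remark~\ref{rem:WZ}.

Theorem~\ref{thm:main} follows from an integral inequality of Simons type. Let $\{X_\alpha\}$ be an orthonormal basis of $2$-forms, and define the vector field
\begin{equation}\label{eq:v}
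v=*\sum_\alpha W(X_\alpha)\wedge W(X_\alpha).
\end{equation}
Up to a constant factor, $v$ is the Hodge dual of the first Pontryagin form. Its length does not depend on the local orientation.

\begin{theorem}\label{thm:integral}
Every closed Einstein five-manifold with $\Ric=4g$ satisfies
\[
\int_M\big(3|W|^4+|v|^2\big)\big(|W|-3\sqrt2\big)\geqslant\frac9{8\sqrt2}\int_M\big|\nabla|W|^2\big|^2 .
\]
\end{theorem}

Our strategy comes from the work of Xu--Zhao \cite{XZ} on minimal submanifolds of spheres, which builds on Li--Zhao \cite{LZ} and Lei \cite{Lei}. They pass the threshold of a sharp algebraic inequality by showing that its almost extremal tensors are obstructed by the Ricci commutation identity. The sharp theorem for submanifolds was then proved by Ge--Jia--Li \cite{GJL} with weighted divergence identities. For Einstein metrics, second derivatives of the curvature were exploited earlier in \cite{CM,Poljsak}.

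The new point is that the single vector field $v$ carries the whole obstruction. We show that $|v|^2$ controls the amount by which the cubic term can exceed its value on $\Sph^2\times\Sph^3$. On the other hand, $v$ is divergence free, so the Ricci identity bounds its derivative from below. Since $v$ vanishes on $\Sph^2\times\Sph^3$, a weighted combination of the two estimates gives the sharp constant.

\section{Preliminaries}

Let $e_1,\dots,e_5$ be an oriented orthonormal basis of $\RR^5$. The $2$-forms $e_i\wedge e_j$, $i<j$, are orthonormal in $\Lambda^2=\Lambda^2\RR^5$. Denote by $\cW$ the space of algebraic Weyl operators on $\Lambda^2$, and by $\pr$ the orthogonal projection onto $\cW$. For $\xi\in\RR^5$ define a symmetric operator on $\Lambda^2$ by $\Gamma_\xi X=*(\xi\wedge X)$. A subscript $i$ stands for $\xi=e_i$.

We recall the spinor description of these spaces; see \cite{FH} for the representation theory. The spin module $\Sigma\cong\CC^4$ of $\mathrm{Spin}(5)=\mathrm{Sp}(2)$ has an invariant Hermitian product and an invariant symplectic form, written $[ab]$. It carries trace-free self-adjoint Clifford matrices $\sigma_\xi$ with
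\[
\sigma_\xi^2=|\xi|^2,\qquad[\sigma_\xi a,b]=[a,\sigma_\xi b].
\]
There are equivariant identifications
\[
\Lambda^2\otimes\CC=\Sym^2\Sigma,\qquad
\cW\otimes\CC=\Sym^4\Sigma\subset\Sym^2\Sigma\otimes\Sym^2\Sigma,
\]
under which $\pr$ is total symmetrization. On tensor powers of $\Sigma$, let $\ip\cdot\cdot$ be the bilinear form induced by the symplectic form, and let $(\cdot,\cdot)$ be the Hermitian product. We scale them so that both extend the Euclidean product of $\Lambda^2$, and hence that of $\cW$. All norms are Hermitian. Products of spinors are symmetrized, so that $\ip{a^4}{b^4}=[ab]^4$, and $a^4$ is the operator $b^2\mapsto[ab]^2a^2$. Every element of $\Sym^4\Sigma$ is a finite sum of fourth powers.

A superscript $(m)$ indicates that a matrix acts on the $m$-th tensor factor. For a unit vector $\xi$, let $\Sigma_\pm$ be the eigenspaces of $\sigma_\xi$. Then $\Sym^2\Sigma_\pm$ are the self-dual and anti-self-dual forms on $\xi^\perp$, and $\Sigma_+\Sigma_-$ is $\xi\wedge\xi^\perp$. With the appropriate sign of $\sigma$, we therefore have $\Gamma_\xi=\frac12(\sigma_\xi^{(1)}+\sigma_\xi^{(2)})$. Hence
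\[
\gamma_\xi W:=\frac12(\Gamma_\xi W+W\Gamma_\xi)=\frac14\sum_{m=1}^4\sigma_\xi^{(m)}W
\]
defines a symmetric operator on $\cW$ of operator norm at most $|\xi|$.

For $W\in\cW$ set
\[
w=|W|^2,\qquad Q=3\pr(W^2),\qquad\rho=\ip QW=3\tr W^3 .
\]
The gradient of $\rho$ on $\cW$ is $3Q$. The vector \eqref{eq:v} satisfies
\begin{equation}\label{eq:vgamma}
\ip v\xi=\tr(\Gamma_\xi W^2)=\ip{\gamma_\xi W}W .
\end{equation}
The Weyl operator of $\Sph^2(1/2)\times\Sph^3(1/\sqrt2)$ is diagonal in a basis $e_i\wedge e_j$. Its eigenvalues are $3,1,-1$, with multiplicities $1,3,6$. So on this product
\begin{equation}\label{eq:model}
w=18,\qquad\rho=72,\qquad v=0 .
\end{equation}

\begin{lemma}
On an Einstein five-manifold with $\Ric=4g$,
\begin{equation}\label{eq:bochner}
\frac12\Delta w=|\nabla W|^2+8w-2\rho .
\end{equation}
\end{lemma}

\begin{proof}
This formula is known; compare \cite{Tran}. Hamilton's identity \cite{Hamilton}, in the notation of \cite{BW}, gives $\Delta W=8W-2(W^2+W^\#)$. By the first fundamental theorem for the symplectic group, an invariant trilinear form takes at $(a^4,b^4,c^4)$ a value proportional to $[ab]^2[bc]^2[ca]^2$. Thus $\ip{W^2+W^\#}W$ is a constant multiple of $\rho$. On the product we have $\Delta W=0$, so this cubic equals $4w=72$ there. By \eqref{eq:model}, the constant is $1$.
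\end{proof}

We shall use the Fierz identity. The operator $F=\sum_i\sigma_i\otimes\sigma_i$ is scalar on the three irreducible summands of $\Sigma\otimes\Sigma$, which have dimensions $10,5,1$. It equals $5$ on the invariant line. Let $P$ be the flip of the two factors. Since $\tr F=0$ and $\tr(FP)=20$, the other two eigenvalues are $1$ and $-3$. Hence
\begin{equation}\label{eq:F}
F=2P-1+8\pi,
\end{equation}
where $\pi$ is the projection onto the invariant line, given by $\ip{\pi(a\otimes b)}{c\otimes d}=\frac14[ab][cd]$.

Let $\{ab\}=-\{ba\}\in\CC^5$ be the vector with components $[\sigma_ia,b]$. Pairing $F(a\otimes c)$ with $b\otimes d$, we get
\begin{equation}\label{eq:fierz}
\sum_i\{ab\}_i\{cd\}_i=-[ab][cd]-2[ac][db]-2[ad][bc].
\end{equation}
The cases $c=a$ and $c=b$ show that
\begin{equation}\label{eq:eigen}
\sigma_{\{ab\}}a=[ab]a,\qquad\sigma_{\{ab\}}b=[ab]b .
\end{equation}

For $Y=(Y_1,\dots,Y_5)\in(\Sym^4\Sigma)^5$, put $Y_\xi=\sum_i\xi_iY_i$ and
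\[
DY=\sum_i\sigma_i^{(1)}Y_i\in\Sigma\otimes\Sym^3\Sigma .
\]
The next lemma is a form of the refined Kato inequality; compare \cite{CGH}.

\begin{lemma}\label{lem:kato}
Let $T,Y\in\cW^5$ and suppose $DT=0$. Then
\[
\ip TY^2\leqslant|T|^2\Big(|Y|^2-\frac13|DY|^2\Big).
\]
In particular, $|T_\xi|^2\leqslant\frac23|T|^2$ for every unit vector $\xi$.
\end{lemma}

\begin{proof}
On $\Sigma\otimes\Sym^3\Sigma$ we have $\pr=\frac14(1+\sum_{m=2}^4P^{(1m)})$, so $\sum_mP^{(1m)}\geqslant-1$. The adjoint of $D$ is $(D^*\phi)_i=\pr(\sigma_i^{(1)}\phi)$. By \eqref{eq:F}, $FP=2-P-8\pi\leqslant2-P$. Therefore
\[
DD^*=\frac14\Big(5+\sum_{m=2}^4(FP)^{(1m)}\Big)\leqslant\frac14(5+6+1)=3 .
\]
So the component of $Y$ orthogonal to $\ker D$ has squared norm at least $\frac13|DY|^2$, which gives the first assertion. For the second, take $Y_i=\xi_iT_\xi$ and note that $|DY|=|Y|=|T_\xi|$.
\end{proof}

\section{A key proposition}

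For $W\in\cW$ define
\[
U_\xi=3\pr(W\Gamma_\xi W),\qquad Z_\xi=2U_\xi-\gamma_\xi Q .
\]
The following proposition bounds $Z_\xi$ from above and computes two of its components. In the next section these facts are compared at a maximum point of the cubic term.

\begin{proposition}\label{prop:key}
For every $W\in\cW$ and every unit vector $\xi$,
\begin{gather}
\frac{15}2|Z_\xi|^2+54|Q|^2\leqslant48w^2+\frac{348}7|v|^2,\label{eq:keyA}\\
\ip{Z_\xi}W=\ip{\gamma_\xi Q}W,\label{eq:keyB}\\
3\ip{Z_\xi}Q=2w\ip v\xi+4\ip{\gamma_\xi W}{\gamma_vW}-\ip{\gamma_\xi Q}Q.\label{eq:keyC}
\end{gather}
\end{proposition}

\begin{proof}
Consider the symmetric $3$-tensor
\[
E_{ijk}=\ip{\sigma_i^{(1)}\sigma_j^{(2)}\sigma_k^{(3)}W}W .
\]
It is real, because $W$ is real and the operator applied to it is self-adjoint. Appendix~\ref{app} verifies the two polynomial identities
\begin{gather}
20|U|^2+3|E|^2+44|Q|^2=48w^2+51|v|^2,\label{eq:scalarid}\\
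3\ip{U_\xi}Q=\ip{\gamma_\xi Q}Q+w\ip v\xi+2\ip{\gamma_\xi W}{\gamma_vW},\label{eq:vectorid}
\end{gather}
where $|U|^2=\sum_i|U_i|^2$. Formula \eqref{eq:keyC} is a restatement of \eqref{eq:vectorid}. Formula \eqref{eq:keyB} follows from
\[
\ip{U_\xi}W=3\tr(\Gamma_\xi W^3)=\ip Q{\gamma_\xi W}.
\]

To prove \eqref{eq:keyA}, write $W=\sum_aa^4$, where $a$ runs over a finite family of spinors. Then
\begin{equation}\label{eq:QU}
Q=3\sum_{a,b}[ab]^2a^2b^2,\qquad U_i=3\sum_{a,b}[ab]\{ab\}_i\,a^2b^2 .
\end{equation}
By \eqref{eq:eigen}, $DU=Q$. Since $F=1$ on $\Sym^2\Sigma$, the tuple $\gamma Q=(\gamma_iQ)_i$ satisfies $D(\gamma Q)=\frac14(5+3)Q=2Q$. Thus $DZ=0$, and Lemma~\ref{lem:kato} gives
\begin{equation}\label{eq:Zkato}
|Z|^2\geqslant\frac32|Z_\xi|^2 .
\end{equation}
Moreover $\ip Y{\gamma Q}=\ip{DY}Q$ for all $Y\in\cW^5$. Hence $\ip U{\gamma Q}=|Q|^2$ and $|\gamma Q|^2=2|Q|^2$, so that $|Z|^2=4|U|^2-2|Q|^2$. Now \eqref{eq:scalarid} becomes
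\begin{equation}\label{eq:sos}
5|Z|^2+3|E|^2+54|Q|^2=48w^2+51|v|^2 .
\end{equation}
Finally, $\sum_iE_{iik}=v_k$, again because $F=1$ on $\Sym^2\Sigma$. The trace part of $E$ is therefore $\frac17(\delta_{ij}v_k+\delta_{jk}v_i+\delta_{ki}v_j)$, and so $|E|^2\geqslant\frac37|v|^2$. Inserting this and \eqref{eq:Zkato} into \eqref{eq:sos} proves \eqref{eq:keyA}.
\end{proof}

\section{The algebraic estimate}

Put $\mu_0=2\sqrt2/9$, so that $\mu_0^2=8/81$.

\begin{lemma}\label{lem:cubic}
Every $W\in\cW$ satisfies
\begin{equation}\label{eq:cubic}
|W|\,\rho\leqslant\mu_0\big(3w^2+|v|^2\big).
\end{equation}
If equality holds, then $v=0$.
\end{lemma}

\begin{proof}
Let $\mu$ be the maximum of $\rho/(3+|v|^2)$ on the unit sphere of $\cW$. By \eqref{eq:model}, $\mu\geqslant\mu_0$. It is enough to show that $v=0$ at every maximum point. Indeed, \eqref{eq:keyA} then gives $9\mu^2=\rho^2\leqslant|Q|^2\leqslant8/9$ there, so $\mu=\mu_0$.

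Suppose that $W$ is a maximum point with $x:=|v|>0$. Set
\[
V=x^2,\qquad\xi=v/x,\qquad N=\gamma_\xi W-xW,\qquad\tau=|N|^2 .
\]
By \eqref{eq:vgamma}, we have $x\leqslant1$, $N\perp W$ and $|\gamma_\xi W|^2=V+\tau$. The function $\rho-\mu|v|^2$ on the unit sphere is also maximal at $W$. Its gradient in $\cW$ is $3Q-4\mu x\gamma_\xi W$, which must be a multiple of $W$. Therefore
\begin{equation}\label{eq:EL}
Q=\rho W+\frac43\mu xN,\qquad\rho=\mu(3+V).
\end{equation}
Write $Z_\xi=AW+Z'$ with $Z'\perp W$. By \eqref{eq:keyB} and \eqref{eq:EL},
\[
A=\mu x\Big(3+V+\frac43\tau\Big).
\]
We estimate $-\ip{Z'}N$ from both sides.

For the lower bound, \eqref{eq:EL} gives
\[
\ip{\gamma_\xi Q}Q=\rho^2x+\frac83\rho\mu x\tau+\frac{16}9\mu^2V\ip{\gamma_\xi N}N .
\]
Since $4\mu x\ip{Z'}N=3\ip{Z_\xi}Q-3\rho A$, it follows from \eqref{eq:keyC} that
\[
4\mu x\ip{Z'}N=2x(1+2V+2\tau)-4\rho^2x-\frac{20}3\rho\mu x\tau-\frac{16}9\mu^2V\ip{\gamma_\xi N}N .
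\]
Using $\ip{\gamma_\xi N}N\geqslant-\tau$, we get
\[
-\ip{Z'}N\geqslant\mu\Big[(3+V)^2+\frac53(3+V)\tau-\frac49x\tau\Big]-\frac{1+2V+2\tau}{2\mu}.
\]
The bracket is positive, so the right-hand side increases with $\mu$, and we may replace $\mu$ by $\mu_0$. This yields
\[
-\frac{\ip{Z'}N}{\mu_0}\geqslant\frac{63}{16}-\frac{33}8V+V^2+\Big(\frac53V-\frac49x-\frac{41}8\Big)\tau .
\]
Now $\frac23x^2-\frac49x\geqslant-\frac2{27}$ and $\frac{41}8+\frac2{27}<\frac{26}5$. Hence
\begin{equation}\label{eq:lower}
-\frac{\ip{Z'}N}{\mu_0}\geqslant\frac{63}{16}-\frac{33}8V+V^2-\frac{26}5\tau+V\tau .
\end{equation}

For the upper bound, substitute $|Z_\xi|^2=A^2+|Z'|^2$ and $|Q|^2=\mu^2[(3+V)^2+\frac{16}9V\tau]$ into \eqref{eq:keyA}. Since $\mu^2\geqslant8/81$,
\[
\frac{15}2|Z'|^2\leqslant V\Big[\frac{124}7-\frac{16}3V-\frac{256}{27}\tau-\frac{20}{27}\Big(3+V+\frac43\tau\Big)^2\Big].
\]
Divide by $\frac{15}2\mu_0^2=\frac{20}{27}$. As $\frac{124}7\cdot\frac{27}{20}<24$ and $(3+V+\frac43\tau)^2\geqslant9+6V+8\tau+V^2$, we obtain
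\[
|Z'|^2\leqslant\mu_0^2VL,\qquad L:=15-\frac{66}5V-\frac{104}5\tau-V^2 .
\]
In particular $L\geqslant0$, and
\begin{equation}\label{eq:upper}
-\frac{\ip{Z'}N}{\mu_0}\leqslant\sqrt{V\tau L}\leqslant V\tau+\frac L4 .
\end{equation}

When \eqref{eq:lower} and \eqref{eq:upper} are combined, all terms containing $\tau$ cancel, and we are left with
\[
\frac54V^2-\frac{33}{40}V+\frac3{16}\leqslant0 .
\]
This is impossible, because the discriminant $\frac{1089}{1600}-\frac{15}{16}$ is negative.
\end{proof}

\begin{remark}\label{rem:cubic}
Proposition~\ref{prop:key} also gives the maximum of $\rho$ itself on the unit sphere, a question discussed in \cite{BCDM}. At a critical point we have $Q=\rho W$. If $v=0$, then $\rho^2\leqslant8/9$. Otherwise \eqref{eq:keyB} and \eqref{eq:keyC}, with $\xi=v/|v|$, give $\rho^2=\frac12+|\gamma_\xi W|^2\leqslant\frac32$. The value $\rho^2=3/2$ is attained by the normalized Weyl operator of $\CC P^2$, whose nonzero eigenvalues are $(2,-1,-1)/\sqrt6$. Inserted into \eqref{eq:bochner}, the sharp bound $\rho\leqslant\sqrt{3/2}\,|W|^3$ gives only the constant $32/3$.
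\end{remark}

\section{The Ricci-commutation obstruction}

We now show that the correction term in \eqref{eq:cubic} is controlled by $\nabla W$. We first need an algebraic lemma.

\begin{lemma}\label{lem:test}
Let $W\in\cW$ and $X=\sum_{k<i}X_{ki}e_k\wedge e_i\in\Lambda^2$, with $X_{ik}=-X_{ki}$. Put $Y_k=\sum_iX_{ki}\gamma_iW$. Then
\[
|Y|^2-\frac13|DY|^2\leqslant\frac34|X|^2w .
\]
\end{lemma}

\begin{proof}
We claim that
\begin{gather}
|Y|^2\leqslant\frac32|X|^2w,\label{eq:Ybound}\\
9|Y|^2+4\Big|\sum_k\gamma_kY_k\Big|^2+9|W(X)|^2=4|DY|^2+\frac92|X|^2w.\label{eq:Yid}
\end{gather}
These imply $|Y|^2-\frac13|DY|^2\leqslant\frac14|Y|^2+\frac38|X|^2w\leqslant\frac34|X|^2w$, as desired.

First let $X=e_1\wedge e_2$. The matrices $\sigma_1$, $\sigma_2$ and $\sigma_0:=-\mathrm i\sigma_1\sigma_2$ satisfy the Pauli relations. So the self-adjoint operators $J_l=\frac12\sum_m\sigma_l^{(m)}$ satisfy $[J_1,J_2]=\mathrm iJ_0$ and its cyclic permutations. Put
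\[
\alpha=|J_1W|^2+|J_2W|^2,\qquad\beta=|J_0W|^2 .
\]
The nonzero components of $Y$ are $Y_1=\frac12J_2W$ and $Y_2=-\frac12J_1W$. Thus
\[
|Y|^2=\frac\alpha4,\qquad\Big|\sum_k\gamma_kY_k\Big|^2=\frac\beta{16}.
\]
The commutation relations give $\mathrm i(J_2J_0J_1-J_1J_0J_2)=J_0^2-J_1^2-J_2^2$. Between symmetric tensors, $\sigma_0^{(1)}$ may be replaced by $\frac12J_0$. Hence
\[
|DY|^2=|Y|^2+\operatorname{Re}(Y_1,\mathrm iJ_0Y_2)=\frac\alpha4+\frac{\alpha-\beta}8 .
\]
For $l=1,2$, the operator $\sigma_l\otimes\sigma_l$ acts on $\Lambda^2$ as the reflection $e_l\mapsto-e_l$, and $\sigma_0\otimes\sigma_0$ is minus the product of these two reflections. So $\sum_{l=0}^2\sigma_l\otimes\sigma_l$ equals $-3$ on $X$ and $1$ on $X^\perp$. Expanding $\sum_lJ_l^2$, we find
\[
\alpha+\beta=3w+3\big(w-4|W(X)|^2\big)=6w-12|W(X)|^2 .
\]
These formulas prove \eqref{eq:Ybound} and \eqref{eq:Yid} for decomposable $X$.

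A general $X$ equals $\lambda e_1\wedge e_2+\lambda'e_3\wedge e_4$ in a suitable basis. The two summands contribute to different components of $Y$, so \eqref{eq:Ybound} follows.

The difference of the two sides of \eqref{eq:Yid} is a quadratic form in $X$ which vanishes on decomposable forms. By the Pl\"ucker relations, it equals $\ip{\Gamma_\zeta X}X$ for a unique vector $\zeta$, which depends quadratically and equivariantly on $W$. Since the weights of $\CC^5$ are simple, $\CC^5\otimes\Sym^4\Sigma$ is multiplicity free. Hence $\zeta=\kappa v$ for a universal constant $\kappa$.

To find $\kappa$, split $\Sigma$ by $\sigma_5$. Take a unit $W\in\cW\cap\Sym^4\Sigma_+$ and a unit $X\in\Lambda^2\cap\Sym^2\Sigma_-$. Then $v=e_5$, $\ip{\Gamma_vX}X=-1$ and $W(X)=0$. The irreducible $\mathrm{Spin}(4)$-module $\Sym^4\Sigma_+\otimes\Sym^2\Sigma_-$ does not occur in $\Sigma^{\otimes4}$. So $DY=0$, and $\sum_k\gamma_kY_k=\pr(DY)=0$. For $\eta\perp e_5$, the matrix $\sigma_\eta$ interchanges $\Sigma_\pm$. The four tensors $\sigma_\eta^{(m)}W$ are then orthogonal, so $|\gamma_\eta W|^2=\frac14|\eta|^2$ and $|Y|^2=\frac12$. Both sides of \eqref{eq:Yid} equal $\frac92$, and therefore $\kappa=0$.
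\end{proof}

\begin{lemma}\label{lem:ricci}
On a closed Einstein five-manifold with $\Ric=4g$,
\begin{equation}\label{eq:obstruction}
\int_Mw\,|\nabla W|^2\geqslant\frac83\int_M|v|^2 .
\end{equation}
\end{lemma}

\begin{proof}
After passing to a double cover, we may assume that $M$ is oriented. Spinors are used only pointwise, so no spin structure is needed.

Put $T_k=\nabla_kW$. The second Bianchi identity says that $\sum_ke_k\wedge T_k(X)=0$ for all $X$, that is, $\sum_k\Gamma_kT_k=0$. Taking transposes gives $\sum_kT_k\Gamma_k=0$ as well. By \eqref{eq:vgamma},
\[
\nabla_kv_i=2\ip{\gamma_iW}{T_k},\qquad\Div v=2\Big\langle W,\sum_k\gamma_kT_k\Big\rangle=0 .
\]
In terms of $\phi_m=\sum_k\sigma_k^{(m)}T_k$, the Bianchi identity reads $\phi_1+\phi_2=0$. Since each $T_k$ is totally symmetric, also $\phi_1+\phi_3=\phi_2+\phi_3=0$. Thus $DT=\phi_1=0$.

For a unit $2$-form $X$, and $Y$ as in Lemma~\ref{lem:test}, we have
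\[
\ip{dv}X=\sum_{k,i}X_{ki}\nabla_kv_i=2\ip TY .
\]
Lemmas~\ref{lem:kato} and \ref{lem:test} therefore give
\begin{equation}\label{eq:dv}
|dv|^2=\sum_{k<i}(\nabla_kv_i-\nabla_iv_k)^2\leqslant3w|\nabla W|^2 .
\end{equation}

On the other hand, the Ricci commutation identity gives
\[
\sum_k\nabla_k\nabla_iv_k=\nabla_i\Div v+\Ric(v,e_i)=4v_i .
\]
Multiplying by $v_i$ and integrating by parts, we get
\[
8\int_M|v|^2=-2\int_M\sum_{k,i}\nabla_kv_i\nabla_iv_k
=\int_M\Big(|dv|^2-\frac12\sum_{k,i}(\nabla_kv_i+\nabla_iv_k)^2\Big)\leqslant\int_M|dv|^2 .
\]
Together with \eqref{eq:dv}, this proves \eqref{eq:obstruction}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:integral}]
\textbf{Step 1.} Multiply \eqref{eq:bochner} by $w$ and integrate. Applying Lemma~\ref{lem:ricci} and then Lemma~\ref{lem:cubic}, we obtain
\begin{equation}\label{eq:chain}
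\begin{aligned}
\frac12\int_M|\nabla w|^2
&=\int_M\big(2w\rho-8w^2-w|\nabla W|^2\big)\\
&\leqslant\int_M\Big(2w\rho-\frac83\big(3w^2+|v|^2\big)\Big)\\
&\leqslant\frac{4\sqrt2}9\int_M\big(3w^2+|v|^2\big)\big(|W|-3\sqrt2\big).
\end{aligned}
\end{equation}
This is Theorem~\ref{thm:integral}.

\medskip
\noindent\textbf{Step 2.} Suppose that $W\not\equiv0$ and $w\leqslant18$ on $M$. The last integrand in \eqref{eq:chain} is nonpositive, so every line of \eqref{eq:chain} vanishes. Hence $w\equiv18$, and equality holds in \eqref{eq:cubic} at every point. By Lemma~\ref{lem:cubic}, $v=0$ and $\rho=72$. Now \eqref{eq:bochner} gives $\nabla W=0$, so $M$ is locally symmetric.

\medskip
\noindent\textbf{Step 3.} By Cartan's classification \cite[Chapter~7]{Besse}, a simply connected five-dimensional symmetric space of compact type is $\Sph^5$, $\Sph^2\times\Sph^3$ or $\mathrm{SU}(3)/\mathrm{SO}(3)$. Each has only one symmetric metric with $\Ric=4g$. The first has $w=0$. The curvature operator of the last has trace $10$, and is a multiple of the projection onto the three-dimensional holonomy algebra. So it has
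\[
w=3\Big(\frac{10}3\Big)^2-10=\frac{70}3>18 .
\]
Therefore the universal cover of $M$ is $\Sph^2(1/2)\times\Sph^3(1/\sqrt2)$. Conversely, this product has $w\equiv18$ by \eqref{eq:model}.
\end{proof}

\begin{remark}\label{rem:WZ}
The homogeneous Einstein metrics on circle bundles over $\Sph^2\times\Sph^2$ (see \cite{WZ}) show that there is no gap above $18$. Let $a,b>0$ satisfy $a^2+b^2=2$. Give the two spheres curvatures $4+2a^2$ and $4+2b^2$, with area forms $\omega_1,\omega_2$. For a sequence of values $b\to0$, the two periods of $2(a\omega_1+b\omega_2)$ have rational ratio. This form is then $de^5$, where $e_5$ is the unit vertical Killing field of a circle bundle. O'Neill's formulas give
\begin{gather*}
K_{12}=4-a^2,\quad K_{34}=4-b^2,\quad K_{15}=K_{25}=a^2,\quad K_{35}=K_{45}=b^2,\\
|R_{1234}|=2ab,\quad|R_{1324}|=|R_{1423}|=ab,
\end{gather*}
and the other independent components vanish. Thus $\Ric=4g$ and $|W|^2\equiv18+6a^2b^2$.
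\end{remark}

\appendix

\section{Verification of the quartic identities}\label{app}

Write $W=\sum_aa^4$. Each quartic expression in $W$ is then a sum over ordered quadruples $(a,b,c,d)$. Put
\begin{gather*}
s=[ab][cd],\qquad t=[ac][db],\qquad u=[ad][bc],\\
p=s+t+u,\qquad q=st+tu+us,\qquad r=stu .
\end{gather*}
A cyclic permutation of $b,c,d$ permutes $s,t,u$ cyclically. So it suffices to check an identity after summing its general term cyclically. By \eqref{eq:fierz} and direct expansion,
\[
\sum_i\{ab\}_i\{cd\}_i=s-2p,\qquad\ip{a^2b^2}{c^2d^2}=\frac\varphi6,\qquad\varphi:=t^2+u^2-4tu .
\]

\medskip
\noindent\textbf{A.1 The scalar identity}

In addition to \eqref{eq:QU}, we have
\[
w=\sum_{a,b}[ab]^4,\qquad v=\sum_{a,b}[ab]^3\{ab\},\qquad E=\sum_{a,b}[ab]\{ab\}^{\otimes3}.
\]
The required cyclic sums are
\begin{gather*}
\textstyle\sum s^2=p^2-2q,\qquad\sum s^3=p^3-3pq+3r,\qquad\sum s^4=p^4-4p^2q+2q^2+4pr,\\
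\textstyle\sum s\varphi=pq-15r,\qquad\sum s^2\varphi=2q^2-8pr .
\end{gather*}
The table lists each general term and the coefficients of its cyclic sum.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|rrrr}
&\text{general term}&p^4&p^2q&q^2&pr\\\hline
w^2&s^4&1&-4&2&4\\
|v|^2&s^3(s-2p)&-1&2&2&-2\\
|E|^2&s(s-2p)^3&-1&-10&2&-14\\
|Q|^2&\frac32s^2\varphi&0&0&3&-12\\
|U|^2&\frac32s(s-2p)\varphi&0&-3&3&33
\end{array}
\]
Both sides of \eqref{eq:scalarid} have coefficients $(-3,-90,198,90)$.

\medskip
\noindent\textbf{A.2 The vector identity}

Apply $\exp(\varepsilon\sigma_\xi/2)$ to all four spinors, and let a dot denote the derivative at $\varepsilon=0$. The derivative of $[ab]$ is $\{ab\}_\xi=[\sigma_\xi a,b]$. Since $p$ is an alternating $4$-form on $\Sigma$ and $\tr\sigma_\xi=0$,
\begin{equation}\label{eq:pdot}
\dot s+\dot t+\dot u=0 .
\end{equation}
Separating the terms in which the two Clifford matrices act on the same tensor factor, we get
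\[
\ip{\gamma_\xi W}{\gamma_vW}=\frac14w\ip v\xi+\frac34\sum_{a,b}[ab]^2\{ab\}_\xi\{ab\}_v .
\]
After averaging over the interchange $(a,b)\leftrightarrow(c,d)$, the general terms are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l}
\ip{U_\xi}Q&\frac34s\varphi\,\dot s\\
\ip{\gamma_\xi Q}Q&\frac38s^2\dot\varphi\\
w\ip v\xi+2\ip{\gamma_\xi W}{\gamma_vW}&\frac34s^3\dot s+\frac34s^2(s-2p)\dot s=-\frac32s^2(t+u)\dot s
\end{array}
\]
In the second line, each term of $\varphi$ is a product of four brackets, and $\gamma_\xi$ averages over them. Here $\dot\varphi=2(t-2u)\dot t+2(u-2t)\dot u$.

Subtract the right-hand side of \eqref{eq:vectorid} from the left-hand side, and sum cyclically. The coefficient of $\dot s$ is
\[
\frac94s\varphi-\frac34\big[t^2(s-2u)+u^2(s-2t)\big]+\frac32s^2(t+u)=\frac32(pq-9r).
\]
This is symmetric in $s,t,u$, so $\dot t$ and $\dot u$ have the same coefficient. By \eqref{eq:pdot} the cyclic sum vanishes, which proves \eqref{eq:vectorid}.

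\begin{thebibliography}{99}

\bibitem{Besse} A. L. Besse, \emph{Einstein Manifolds}, Springer, Berlin, 1987.

\bibitem{BW} C. B\"ohm and B. Wilking, Manifolds with positive curvature operators are space forms, \emph{Ann. of Math.} \textbf{167} (2008), 1079--1097.

\bibitem{BCDM} L. Branca, G. Catino, D. Dameno and P. Mastrolia, Rigidity of Einstein manifolds with positive Yamabe invariant, arXiv:2403.08647.

\bibitem{CGH} D. M. J. Calderbank, P. Gauduchon and M. Herzlich, Refined Kato inequalities and conformal weights in Riemannian geometry, \emph{J. Funct. Anal.} \textbf{173} (2000), 214--255.

\bibitem{CM} G. Catino and P. Mastrolia, Bochner type formulas for the Weyl tensor on four dimensional Einstein manifolds, arXiv:1612.00627.

\bibitem{FH} W. Fulton and J. Harris, \emph{Representation Theory: A First Course}, Springer, New York, 1991.

\bibitem{GJL} J. Ge, K. Jia and F. Li, The sharp first gap for minimal submanifolds in spheres, arXiv:2611.08126.

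\bibitem{GL} M. J. Gursky and C. LeBrun, On Einstein manifolds of positive sectional curvature, \emph{Ann. Global Anal. Geom.} \textbf{17} (1999), 315--328.

\bibitem{Hamilton} R. S. Hamilton, Four-manifolds with positive curvature operator, \emph{J. Differential Geom.} \textbf{24} (1986), 153--179.

\bibitem{Huisken} G. Huisken, Ricci deformation of the metric on a Riemannian manifold, \emph{J. Differential Geom.} \textbf{21} (1985), 47--62.

\bibitem{Lei} L. Lei, Rigidity of minimal submanifolds in spheres of higher codimension, arXiv:2609.04393.

\bibitem{LZ} F. Li and Y. Zhao, A curvature gap for minimal submanifolds in spheres, arXiv:2608.16095.

\bibitem{Poljsak} K. Poljsak, Towards finding the second best Einstein metric in low dimensions, arXiv:2311.02404.

\bibitem{Singer} M. Singer, Positive Einstein metrics with small $L^{n/2}$-norm of the Weyl tensor, \emph{Differential Geom. Appl.} \textbf{2} (1992), 269--274.

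\bibitem{Tran} H. Tran, On closed manifolds with harmonic Weyl curvature, \emph{Adv. Math.} \textbf{322} (2017), 861--891.

\bibitem{WZ} M. Y. Wang and W. Ziller, Einstein metrics on principal torus bundles, \emph{J. Differential Geom.} \textbf{31} (1990), 215--248.

\bibitem{XZ} H. Xu and E. Zhao, The pinching constant for closed minimal submanifolds of high codimension in the sphere, arXiv:2609.04631.

\end{thebibliography}

\end{document}
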